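\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\wid}{\operatorname{wd}}

\title{The optimal exponent for the expander $A(A+a)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Murphy, Roche-Newton and Shkredov showed that several expanders grow with an exponent slightly above $3/2$. We prove that the true exponent is $2$. More precisely, every finite set $A\subset\mathbb C$ satisfies
\begin{align*}
\exists a\in A\text{ such that }|A(A+a)|&\geq |A|^{2-o(1)},\\
|A(A\pm A)|&\geq |A|^{2-o(1)},\\
\exists a\in A\text{ such that }|(A+a)(A+a)|&\geq |A|^{2-o(1)},
\end{align*}
where each $o(1)$ is $O(\sqrt{\log\log|A|/\log|A|})$. The proof uses heights in number fields in place of incidence geometry.
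\end{abstract}
\maketitle

\section{Introduction}

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ when $X$ is at most an absolute constant times $Y$. A subscript records a parameter on which the constant may depend. The symbol $\gtrsim$ also hides powers of a logarithm. We use $\log$ for the logarithm to base $2$ and $\ln$ for the natural logarithm, and for $n\geq4$ we put
$$\Theta(n)=\exp\sqrt{\log n\log\log n}=n^{o(1)}.$$

For finite sets $A$ and $B$ in a field, the \textit{sum set} and the \textit{product set} are
$$A+B=\{a+b:a\in A,b\in B\},\qquad AB=\{ab:a\in A,b\in B\}.$$
A guiding principle of sum-product theory is that a set built from $A$ by using both operations should be much larger than $A$. One precise form of this principle is Balog's conjecture (see \cite{MRS1}) that
\begin{equation}\label{balog}
|A(A+A)|\gg_\epsilon|A|^{2-\epsilon}
\end{equation}
for all finite $A\subset\mathbb R$ and all $\epsilon>0$.

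The Szemer\'edi-Trotter Theorem gives the exponent $3/2$, even when one summand is pinned to a suitable element of $A$. The main theorem of Murphy, Roche-Newton and Shkredov \cite{MRS2} passed this threshold for the pinned problem: some $a\in A$ satisfies
$$|A(A+a)|\gtrsim|A|^{\frac32+\frac1{186}}.$$
Bloom \cite{Bl} raised the exponent to $\frac32+\frac1{152}-o(1)$. He also obtained $\frac{32}{21}-o(1)$ for $A(A+A)$ and $\frac{7239}{4733}-o(1)$ for $A(A-A)$. These are the best exponents that we know of in the literature, and all are below $1.53$.

Several neighbouring conjectures have recently turned out to be false. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved the sum-product conjecture over $\mathbb R$. Roche-Newton, Schildkraut and Warren \cite{RSW} then found real sets for which $AA+A$ and $A(A+1)$ are smaller than $|A|^2$ by a power of $|A|$, and they singled out $A(A+A)$ as a case left open. Our main theorem shows that here the conjectured exponent is correct, even in the pinned form.

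\begin{theorem}\label{thm:main}
For every finite $A\subset\mathbb C$ with $|A|\geq4$ there is an element $a\in A$ for which
$$|A(A+a)|\geq\frac{|A|^2}{\Theta(|A|)^{O(1)}}.$$
In fact, this holds for all but at most $|A|/\log|A|$ elements $a\in A$.
\end{theorem}

The exponent $2$ is optimal, since $|A(A+a)|\leq|A|^2$. The multiplication table problem \cite{Fo} shows that some power of $\log|A|$ must be lost when $A=\{1,\dots,N\}$. Our loss is larger, and we do not decide whether a power of $\log|A|$ always suffices.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

After a specialisation, all sets lie in a number field. We consider all discs, for all absolute values of the field at once. They carry a natural measure, and the product formula says that every pair of distinct points is covered by the same weight of discs. Suppose that $|A|=|C|=n$ and that for each $a\in A$ there is a set $B$, of size polynomial in $n$, with $|B(C-a)|\leq|B||C|/k$. We think of $k$ as a saving over the trivial bound.

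Two lemmas drive the argument. The first (Lemma \ref{lem:first}) bounds the total multiplicative growth of the pieces $(C\cap Q)-a$, over discs $Q$ containing $a$, in terms of the growth of $C-a$. The second (Lemma \ref{lem:second}) shows that substantial weight is carried by discs that contain at most roughly $n/k$ points of $C$, together with at least a comparable number of points of $A$. Combined, they produce a configuration that is smaller by a factor of about $k$ and has the same saving up to logarithms. The saving can never exceed the size of the configuration, so iterating gives a bound for $k$.

The arithmetic framework comes from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. From there we take the passage to a number field, the reading of the product formula as an identity for overlaps of pairs, the comparison of a fibre with the whole set by a variance, and the idea of controlling small cells by descent. That theorem is qualitative and concerns a different equation, and we use no result from \cite{OAI}. The new work lies in handling an arbitrary set of multipliers $B$, in allowing the shifts to be unrelated to $C$, and in making the descent quantitative.

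\subsection{Further new results}

Theorem \ref{thm:main} is a special case of the next statement, in which a single shift works for all sets of multipliers up to a given size.

\begin{theorem}\label{thm:general}
Let $A,C\subset\mathbb C$ be finite, let $n=\min\{|A|,|C|\}\geq2$ and let $M\geq4$. Then there is $a\in A$ such that every $B\subset\mathbb C\setminus\{0\}$ with $|B|\leq M$ satisfies
$$|B(C+a)|\geq n|B|\exp\left(-O\left(\sqrt{\log n\log\log M}\right)\right).$$
\end{theorem}

The first consequence contains \eqref{balog}, and gives the optimal exponent in Theorems 2 and 3 of \cite{MRS2}.

\begin{cor}\label{cor:three}
For finite $A\subset\mathbb C$ with $|A|\geq4$, and for either sign,
$$|AA\pm AA|\geq|A(A\pm A)|\geq\frac{|A|^2}{\Theta(|A|)^{O(1)}}.$$
\end{cor}

Since $B$ may depend on $a$, Theorem \ref{thm:general} can be iterated. Write $X^{(s)}$ for the $s$-fold product set of $X$.

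\begin{cor}\label{cor:iter}
Let $A,C\subset\mathbb C$ be finite, let $n=\min\{|A|,|C|\}\geq4$ and let $s\geq2$. Then some $a\in A$ satisfies
$$|(C+a)^{(s)}|\geq\frac{n^s}{\Theta(n)^{O_s(1)}}.$$
\end{cor}

The case $s=2$ proves Conjecture 1 of Fang, He and Zhu \cite{FHZ}, who obtained the exponent $5/3$. They also showed that $|C|^\alpha$ shifts, for fixed $\alpha<1$, are not enough to guarantee $|C|^{2-o(1)}$ products.

Our last result says that few ratios force many sums.

\begin{cor}\label{cor:ratio}
For finite $A\subset\mathbb C\setminus\{0\}$ with $|A|\geq4$, and for either sign,
$$|A\pm A||A/A|^2\geq\frac{|A|^4}{\Theta(|A|)^{O(1)}}.$$
\end{cor}

A bound of this type, with an unspecified power of $|A/A|/|A|$ in place of the square, follows from work of Mudgal \cite{Mu}.

\subsection{The structure of the rest of this paper}

Section \ref{sec:prelim} constructs the measure on discs and defines our measure of multiplicative growth. The two main lemmas occupy sections \ref{sec:first} and \ref{sec:second}. They are combined in section \ref{sec:proof} to give Theorems \ref{thm:main} and \ref{thm:general}, and the corollaries follow in section \ref{sec:cors}. One auxiliary fact about heights is proved in the appendix.

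\section{Notation and preliminary results}\label{sec:prelim}

Fix a number field $K$ and a number $M\geq4$, and put $L=\log(2M)$. No implied constant depends on $K$ or $M$.

For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value extending the usual real or $p$-adic one on $\mathbb Q$, and let $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For archimedean $v$, fix an embedding $\sigma_v:K\to\mathbb C$ with $|x|_v=|\sigma_v(x)|$. The archimedean weights $w_v$ sum to $1$, and the product formula states that $\sum_vw_v\ln|x|_v=0$ for $x\in K^*$. The \textit{height} of $x\in K^*$ is
$$h(x)=\sum_vw_v\ln^+|x|_v=\frac12\sum_vw_v\big|\ln|x|_v\big|,$$
where $\ln^+=\max\{\ln,0\}$. With $h(0)=0$, it satisfies
$$h(xy)\leq h(x)+h(y),\qquad h(x\pm y)\leq h(x)+h(y)+\ln2,$$
and $h(x^j)=|j|h(x)$ for $x\ne0$ and $j\in\mathbb Z$. See \cite[Chapter 1]{BG} for these facts. The following lemma is proved in the appendix.

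\begin{lemma}\label{lem:twopins}
If $a,a',c_1,c_2,c_3\in K$ are distinct, then
$$\sum_{p\in\{a,a'\}}\sum_{i=2}^3h\left(\frac{c_i-p}{c_1-p}\right)\gg1.$$
\end{lemma}

We next define the \textit{discs} of radius $r>0$ at a place $v$.
\begin{itemize}
\item If $v$ is non-archimedean, they are the classes of the equivalence relation $|x-y|_v\leq r$ on $K$. They carry counting measure and have \textit{width} $r$.
\item If $v$ is archimedean, they are the sets $\{x\in K:|\sigma_v(x)-\zeta|\leq r\}$, indexed by $\zeta\in\mathbb C$. They carry area measure in $\zeta$, divided by $\pi r^2$, and have width $2r$.
\end{itemize}
A disc $Q$ remembers its place $v(Q)$, its radius and, in the archimedean case, its centre. Any two of its points are within its width $\wid(Q)$ of each other. Integrating the measures above against $w_v\,dr/r$ and summing over $v$ gives a measure $m$ on the set of all discs. This measure is invariant under the maps $x\mapsto\lambda x+\mu$ with $\lambda\in K^*$ and $\mu\in K$. For $x,y,z\in K$ with $x\neq y$, define
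$$d(x,y,z)=m\{Q:x,y\in Q,\ z\notin Q\}.$$

\begin{lemma}\label{lem:discs}
Let $x,y,z\in K$ with $y,z\neq x$, and put $\xi=(z-x)/(y-x)$. Then
\begin{equation}\label{wide}
m\{Q:x\in Q,\ z\notin Q,\ \wid(Q)\geq|y-x|_{v(Q)}\}\leq h(\xi)+2
\end{equation}
and
\begin{equation}\label{dh}
h(\xi)\leq d(x,y,z)\leq h(\xi)+2.
\end{equation}
Moreover, $d$ is symmetric on triples of distinct points.
\end{lemma}

\begin{proof}
Fix $v$, and write $s=|y-x|_v$ and $t=|z-x|_v$. Among the discs of radius $r$ at $v$, those containing $x$ have mass $1$, and those containing both $x$ and $z$ have mass $\phi(t/r)$. Here $\phi=1_{[0,1]}$ if $v$ is non-archimedean. If $v$ is archimedean, $\pi\phi(u)$ is the area common to two unit discs with centres at distance $u$. In both cases $\phi(u)=0$ for $u>2$, and $0\leq1-\phi(u)\leq\min\{1,u\}$.

A non-archimedean place therefore contributes $w_v\ln^+(t/s)$ to the left side of \eqref{wide}. An archimedean place contributes at most
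$$w_v\int_{s/2}^\infty\min\{1,t/r\}\frac{dr}r\leq w_v(\ln^+(t/s)+2).$$
Summing over $v$ proves \eqref{wide}, and hence the upper bound in \eqref{dh}.

Let $d_v$ be the contribution of $v$ to $d$. Then
\begin{align*}
d_v(x,y,z)-d_v(x,z,y)&=w_v\int_0^\infty(\phi(s/r)-\phi(t/r))\frac{dr}r\\
&=w_v\lim_{R\to\infty}\int_{s/R}^{t/R}\phi(u)\frac{du}u=w_v\ln|\xi|_v.
\end{align*}
As $d_v\geq0$, this gives $d_v(x,y,z)\geq w_v\ln^+|\xi|_v$, and so the lower bound in \eqref{dh}. By the product formula it also gives $d(x,y,z)=d(x,z,y)$. Symmetry in the first two variables is clear.
\end{proof}

We record some consequences. First, for any two-element sets $e,f\subset K$,
\begin{equation}\label{design}
\int(1_{e\subset Q}-1_{f\subset Q})\,dm(Q)=0,
\end{equation}
and the integral converges absolutely. If $e$ and $f$ share a point, this is the symmetry of $d$. Otherwise, pass through a pair that meets both.

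Next, splitting the discs according to whether they contain $u$ gives
\begin{equation}\label{tri}
d(x,y,z)\leq d(x,y,u)+d(x,u,z)\qquad(y,u\neq x).
\end{equation}
Also, if $x_0\neq y_0$ and $\rho(z)=d(x_0,y_0,z)$, then
\begin{equation}\label{base}
|d(x,y,z)-\rho(z)|\leq\rho(x)+\rho(y)\qquad(x\neq y).
\end{equation}
Indeed, let $U$ and $V$ be the families of discs containing $\{x_0,y_0\}$ and $\{x,y\}$ respectively. By \eqref{design} we have $m(V\setminus U)=m(U\setminus V)$. This number bounds the left side of \eqref{base}, and it is at most $\rho(x)+\rho(y)$.

For $x\in K^*$ put $\ell(x)=d(0,1,x)$. By affine invariance,
$$d(a,c,c')=\ell\left(\frac{c'-a}{c-a}\right)\qquad(c,c'\neq a).$$
Lemma \ref{lem:discs} and \eqref{tri} show that
$$\ell(1)=0,\quad\ell(x^{-1})=\ell(x),\quad\ell(xy)\leq\ell(x)+\ell(y),\quad h\leq\ell\leq h+2.$$
Define $\Phi:K^*\to L^2(m)$ by $\Phi(x)(Q)=2^{-1/2}1_{0\in Q}(1_{x\in Q}-1_{1\in Q})$. Then
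\begin{equation}\label{hilbert}
\|\Phi(x)-\Phi(y)\|^2=\tfrac12(d(0,x,y)+d(0,y,x))=\ell(x/y).
\end{equation}

Finally, for a finite non-empty $D\subset K^*$ we define
$$\gamma(D)=\min_{\substack{B\subset K^*\\1\leq|B|\leq M}}\frac{|BD|}{|B|},\qquad H(D)=1+\max_{x,y\in D}\ell(x/y),$$
and we set $\gamma(\emptyset)=0$. The quantity $\gamma(D)$ is a version of the \textit{magnification ratio} from Pl\"unnecke's theory. It is monotone in $D$, it is invariant under dilation, and $1\leq\gamma(D)\leq|D|$ for $D\neq\emptyset$. The next lemma combines the use of a minimising set, as in Petridis \cite{Pe}, with a standard ball-growing argument.

\begin{lemma}\label{lem:local}
For every finite non-empty $D\subset K^*$ there is $B\subset K^*$ with $1\leq|B|\leq M$ such that $|BD|\leq2\gamma(D)|B|$ and $\ell(b/b')\leq2LH(D)$ for all $b,b'\in B$.
\end{lemma}

\begin{proof}
Let $X$ attain the minimum defining $\gamma(D)$. Fix $b_0\in X$ and put $X_i=\{b\in X:\ell(b/b_0)\leq iH(D)\}$. Since $1\leq|X_i|\leq M$, there is an integer $0\leq i\leq\log M$ with $|X_{i+1}|\leq2|X_i|$. If $bx=b'x'$ with $x,x'\in D$, then $\ell(b/b')\leq H(D)$. Hence $X_iD$ and $(X\setminus X_{i+1})D$ are disjoint, and
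$$|X_iD|\leq\gamma(D)|X|-\gamma(D)|X\setminus X_{i+1}|\leq2\gamma(D)|X_i|.$$
Take $B=X_i$.
\end{proof}

\section{A bound on sums of magnification ratios}\label{sec:first}

Our first main lemma says that if $D$ has a small magnification ratio, then so do its intersections with discs around the origin.

\begin{lemma}\label{lem:first}
Let $D\subset K^*$ be finite and non-empty, and let $\mathcal Q$ be the family of discs $Q$ with $0\in Q$ and $|D\cap Q|\leq|D|/2$. Then
$$\int_{\mathcal Q}\gamma(D\cap Q)\,dm(Q)\ll LH(D)\gamma(D).$$
\end{lemma}

\begin{proof}
Write $H=H(D)$ and take $B$ from Lemma \ref{lem:local}. For each place $v$, let $\mu_v$ be a median of the numbers $|b|_v$ with $b\in B$, and put $B_v=\{b\in B:|b|_v\leq\mu_v\}$. Thus $|B_v|\geq|B|/2$, and at least half of the elements $b'\in B$ have $|b'|_v\geq\mu_v$. For $t\in BD$ let
$$\mathcal Q_t=\{Q\in\mathcal Q:t\in B_{v(Q)}(D\cap Q)\}.$$
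By the definition of $\gamma$,
\begin{equation}\label{count}
\frac{|B|}2\int_{\mathcal Q}\gamma(D\cap Q)\,dm\leq\int_{\mathcal Q}|B_{v(Q)}(D\cap Q)|\,dm=\sum_{t\in BD}m(\mathcal Q_t).
\end{equation}

Let $Q\in\mathcal Q_t$ and $v=v(Q)$, so that $t=bx$ with $b\in B_v$ and $x\in D\cap Q$. At least a quarter of the pairs $(b',x')\in B\times D$ satisfy $|b'|_v\geq\mu_v$ and $x'\notin Q$. For these pairs,
$$|t/b'|_v\leq|x|_v\leq\wid(Q),$$
so $Q$ is counted in \eqref{wide} for the triple $(0,t/b',x')$. Since $t\in BD$, every pair $(b',x')$ satisfies $h(b'x'/t)\leq2LH+H$. Averaging over the pairs gives
$$m(\mathcal Q_t)\leq4(2LH+H+2)\ll LH.$$
Insert this into \eqref{count} and use $|BD|\leq2\gamma(D)|B|$.
\end{proof}

We also need a companion estimate, in which $D$ is divided according to the size of $\ell$.

\begin{lemma}\label{lem:scales}
Let $D\subset K^*$ be finite and non-empty. For $j\in\mathbb Z$, let $D_j\subset D$ be such that $2^{j-1}\leq\ell(x)\leq2^{j+2}$ for all $x\in D_j$. Then
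$$\sum_j\gamma(D_j)\leq12L\gamma(D).$$
\end{lemma}

\begin{proof}
Let $B$ attain the minimum defining $\gamma(D)$. For $y\in K^*$ put
$$N(y,j)=|\{b\in B:\ell(b/y)\leq2^j\}|.$$
Call $j$ \textit{active} for $y$ if $N(y,j+3)\geq\max\{1,2N(y,j-3)\}$. As $N(y,j)$ is non-decreasing in $j$ and at most $M$, each residue class modulo $6$ contains at most $L$ active indices. So each $y$ has at most $6L$ active indices.

Let $B_j$ be the set of $b\in B$ for which $j$ is not active. We claim that $j$ is active for every $t=bx$ with $b\in B_j$ and $x\in D_j$. The $\ell$-balls of radius $2^{j-3}$ about $b$ and $t$ are disjoint, and both lie in the ball of radius $2^{j+3}$ about either point. Therefore
$$N(b,j-3)+N(t,j-3)\leq\min\{N(b,j+3),N(t,j+3)\}.$$
We have $N(b,j-3)\geq1$ and $N(b,j+3)<2N(b,j-3)$. Comparing with the first term of the minimum gives $N(t,j-3)<N(b,j-3)$, and comparing with the second then proves the claim. It follows that
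$$\sum_j|B_j|\gamma(D_j)\leq\sum_j|B_jD_j|\leq6L|BD|=6L|B|\gamma(D).$$
On the other hand,
$$\sum_j|B\setminus B_j|\gamma(D_j)\leq\gamma(D)\sum_j|B\setminus B_j|\leq6L|B|\gamma(D).$$
Add these inequalities and divide by $|B|$.
\end{proof}

\section{A conditional lower bound on the weight of small discs}\label{sec:second}

For $0<\epsilon\leq1$, call a finite non-empty set $D\subset K^*$ \textit{$\epsilon$-regular} if
$$\frac1{|D|^2}\sum_{x,y\in D}h(x/y)\geq\epsilon H(D).$$
Here is the second main lemma.

\begin{lemma}\label{lem:second}
For each $0<\epsilon\leq1$ there is a constant $\lambda_\epsilon$ with the following property. Let $A,C\subset K$ be disjoint, with $|C|=n\geq1$ and $n/8\leq|A|\leq n$. Let $q\geq2$ and $k\geq\lambda_\epsilon L^3q$. Suppose that for every $a\in A$ the set $C-a$ is $\epsilon$-regular and $\gamma(C-a)\leq n/k$. Write
$$H=\max_{a\in A}H(C-a),\qquad\alpha(Q)=|A\cap Q|,\qquad\beta(Q)=|C\cap Q|.$$
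Then
$$\int_{\beta\leq n/q}\alpha\min\{\alpha,\beta\}\,dm\gg_\epsilon\frac{n^2H}{L^3}.$$
\end{lemma}

The proof rests on the following fact: two elements of $D$ that take part in the same product are closer, on average, than two independent elements.

\begin{lemma}\label{lem:fibre}
Let $D$ be $\epsilon$-regular, let $H=H(D)$, and let $B$ be as in Lemma \ref{lem:local}. Choose $(b,x)$ uniformly from $B\times D$ and put $t=bx$. Let $x'$ be a conditionally independent copy of $x$ given $t$, and let $(b'',x'')$ be uniform in $B\times D$ and independent of all these variables. Then
$$\E\ell(x/x'')-\E\ell(x/x')\gg_\epsilon H/L^3.$$
\end{lemma}

\begin{proof}
Put $R=2LH$. After subtracting a constant vector from $\Phi$, we may assume that $\E\Phi(x)=0$. This does not affect \eqref{hilbert}. For fixed $z\in K^*$ let
$$F(z)=\E\Phi(zb),\qquad\Psi(z)=\E\ell(zb/b'')-\E\ell(b/b'').$$
By \eqref{hilbert}, the vector $\Phi(zb)$ has variance $\frac12\E\ell(b/b'')$ for every $z$. Expanding $\E\|\Phi(zb)-\Phi(yb'')\|^2$ therefore gives
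$$\|F(z)-F(y)\|^2=\Psi(z/y).$$
For a positive integer $j$, the triangle inequality along $F(1),F(z),\dots,F(z^j)$ now shows that
$$j^2\Psi(z)\geq\Psi(z^j)\geq\ell(z^j)-2R\geq jh(z)-2R.$$
Take $j=\lceil6L/\epsilon\rceil$ and average over $z=x/x''$. By regularity $j\,\E h(x/x'')\geq3R$, so
\begin{equation}\label{psi}
\E\Psi(x/x'')\geq R/j^2\gg_\epsilon H/L.
\end{equation}

Let $u=t/b''$ and $g=\E(\Phi(x)\mid t)$. Then $u/x''=(x/x'')(b/b'')$ and $u/x=b/b''$. Since $x''$ is independent of $u$, and $b''$ is independent of $(x,t)$, we obtain from \eqref{hilbert} that
$$\E\Psi(x/x'')=\E\ell(u/x'')-\E\ell(u/x)=2\E\langle\Phi(u),\Phi(x)\rangle=2\E\langle\Phi(u),g\rangle.$$
Furthermore,
$$\E\|\Phi(u)\|^2\leq\E\|\Phi(u)-\Phi(x'')\|^2\leq R+H\ll LH.$$
By \eqref{psi} and the Cauchy-Schwarz inequality, $\E\|g\|^2\gg_\epsilon H/L^3$. The lemma follows, because
$$\E\ell(x/x'')-\E\ell(x/x')=2\E\langle\Phi(x),\Phi(x')\rangle=2\E\|g\|^2.$$
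\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:second}]
Since $\gamma\geq1$, we have $n\geq k$. Taking $\lambda_\epsilon$ large, we may assume that $n\geq2q$ and $p:=|A|\geq2$. Call a disc \textit{small} if $\beta\leq n/q$, and \textit{large} otherwise. Every small disc omits a point of $C$, so the small discs containing at least two points of $A\cup C$ have finite measure.

Consider three distinct points of $A\cup C$. If exactly two lie in $C$, then $d\leq H$ on this triple. If one or three lie in $C$, then $d\leq2H$, because \eqref{tri} gives
\begin{align*}
d(c,a,a')&\leq d(c,a,c')+d(c,c',a'),\\
d(c,c',c'')&\leq d(c,c',a)+d(c,a,c'').
\end{align*}
Now let $y,z\in A\cup C$ be distinct. A large disc contains at least $n/(2q)$ points of $C\setminus\{y\}$, and so
\begin{equation}\label{large}
m\{Q\text{ large}:y\in Q,\ z\notin Q\}\leq\frac{2q}n\sum_{c\in C\setminus\{y\}}d(y,c,z)\leq4qH.
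\end{equation}

We first prove that
\begin{equation}\label{S}
S:=\int_{\text{small}}\beta(\beta-1)\,dm\gg_\epsilon\frac{n^2H}{L^3}.
\end{equation}
Choose $a\in A$ with $H(C-a)=H$, and apply Lemma \ref{lem:fibre} to $D=C-a$. Put $c=x+a$ and $c'=x'+a$. If $t$ has $r$ representations as a product, then it occurs with probability $r/(n|B|)$, and given $t$ we have $c=c'$ with probability $1/r$. Hence
$$\mathbb P(c=c')=\frac{|BD|}{n|B|}\leq\frac2k.$$
For every disc $Q$ we also have
$$\mathbb P(c,c'\in Q)=\E\big(\mathbb P(c\in Q\mid t)^2\big)\geq\beta^2/n^2.$$
Let $\mathcal L$ be the family of large discs that omit $a$. When $c\neq c'$ we have $\ell(x/x')=d(c,c',a)$. Using \eqref{large} when $c=c'$, we see that in all cases
$$\ell(x/x')\geq m\{Q\in\mathcal L:c,c'\in Q\}-4qH1_{c=c'}.$$
Taking expectations,
$$\E\ell(x/x')\geq\int_{\mathcal L}\frac{\beta^2}{n^2}\,dm-\frac{8qH}k.$$
For the independent pair,
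$$\E\ell(x/x'')=\int_{a\notin Q}\frac{\beta(\beta-1)}{n^2}\,dm\leq\int_{\mathcal L}\frac{\beta^2}{n^2}\,dm+\frac S{n^2}.$$
Lemma \ref{lem:fibre} now gives $S/n^2+8qH/k\gg_\epsilon H/L^3$. This proves \eqref{S} if $\lambda_\epsilon$ is large enough.

It remains to show that the small discs also contain enough points of $A$. Consider the function
$$\psi=\frac{\alpha(\alpha-1)}{p(p-1)}+\frac{\beta(\beta-1)}{n(n-1)}-\frac{2\alpha\beta}{pn}.$$
It is a linear combination of the functions $1_{e\subset Q}$, over two-element sets $e$, and its coefficients sum to zero. Thus $\int\psi\,dm=0$ by \eqref{design}. With $\bar\alpha=\alpha/p$ and $\bar\beta=\beta/n$, we can write
$$\psi=(\bar\alpha-\bar\beta)^2-\frac{\bar\alpha(1-\bar\alpha)}{p-1}-\frac{\bar\beta(1-\bar\beta)}{n-1}.$$
Averaging \eqref{large} over $y,z\in A$ shows that $\bar\alpha(1-\bar\alpha)$ has integral at most $4qH$ over the large discs. The same holds for $\bar\beta(1-\bar\beta)$. Therefore
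$$\int_{\text{small}}\psi\,dm=-\int_{\text{large}}\psi\,dm\leq\frac{4qH}{p-1}+\frac{4qH}{n-1}\leq\frac S{2n^2},$$
where the last step uses \eqref{S}, the bound $8p\geq n\geq\lambda_\epsilon L^3q$, and a large enough choice of $\lambda_\epsilon$. Since $n^2\psi\geq\beta(\beta-1)-16\alpha\beta$, it follows that
$$\int_{\text{small}}\alpha\beta\,dm\geq\frac S{32}.$$
If $1\leq\alpha<\beta/128$ then $\alpha\beta\leq\beta(\beta-1)/64$, so such discs contribute at most $S/64$ to this integral. All other discs satisfy $\alpha\beta\leq128\alpha\min\{\alpha,\beta\}$. Together with \eqref{S}, this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

To apply Lemma \ref{lem:second} we must first arrange regularity. This takes some care, because the heights may range over arbitrarily many scales.

\begin{lemma}\label{lem:reg}
There is an absolute constant $\epsilon>0$ such that the following holds. Let $A,C\subset K$ be disjoint sets of size $n\geq1$, let $k\geq144L$, and suppose that $\gamma(C-a)\leq n/k$ for all $a\in A$. Then there are non-empty $A'\subset A$ and $C'\subset C$ with $|C'|/8\leq|A'|\leq|C'|$ such that, for every $a\in A'$, the set $C'-a$ is $\epsilon$-regular and
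\begin{equation}\label{reg1}
\gamma(C'-a)\leq48L|C'|/k.
\end{equation}
\end{lemma}

\begin{proof}
Note that $n\geq k\geq144$. Once $C'$ is chosen, let $\bar d(a)$ be the mean of $d(c,c',a)$ over pairs of distinct $c,c'\in C'$. We will find $C'$ with $|C'|\geq3$ such that at least $n/4-1$ elements $a\in A$ satisfy both \eqref{reg1} and
\begin{equation}\label{reg2}
d(c,c',a)\leq65\bar d(a)\quad\text{for all distinct }c,c'\in C'.
\end{equation}

For each pair of distinct $x,y\in C$, consider the $\lceil n/2\rceil$-th smallest of the numbers $d(x,y,a)$ with $a\in A$. Let $\tau$ be the least of these medians, attained by the pair $x_0,y_0$, and put $\rho(z)=d(x_0,y_0,z)$.

\textit{Case 1: at least $n/2$ elements $c\in C$ have $\rho(c)\leq4\tau$.} Let $C'$ consist of these elements. Then \eqref{reg1} holds for all $a\in A$, by monotonicity. By the minimality of $\tau$, each pair of distinct $c,c'\in C'$ has $d(c,c',a)\geq\tau$ for at least half of the elements $a\in A$. Hence at least $n/3$ elements $a$ satisfy this inequality for at least a quarter of the pairs, and so have $\bar d(a)\geq\tau/4$. By \eqref{base}, all the values $d(c,c',a)$ lie within $8\tau$ of $\rho(a)$. For these $a$ they are therefore at most $\bar d(a)+16\tau\leq65\bar d(a)$.

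\textit{Case 2: more than $n/2$ elements $c\in C$ have $\rho(c)>4\tau$.} Divide these elements into the classes $C_j$, $j\in\mathbb Z$, on which $2^j\leq\rho(c)<2^{j+1}$. Let $A_0=\{a\in A:\rho(a)\leq\tau\}$, so that $|A_0|\geq n/2$. For distinct $a,a'\in A_0$ and $c\in C_j$, inequality \eqref{base} gives
\begin{equation}\label{dyadic}
2^{j-1}\leq d(a,a',c)=\ell\left(\frac{c-a}{a'-a}\right)\leq2^{j+2}.
\end{equation}
We may thus apply Lemma \ref{lem:scales} to $(C-a)/(a'-a)$. For every $a\in A_0$ it yields
$$\sum_j\gamma(C_j-a)\leq\frac{12Ln}k\leq\frac{24L}k\sum_j|C_j|.$$
So there is a non-empty class $C'=C_j$ for which the mean of $\gamma(C'-a)$ over $a\in A_0$ is at most $24L|C'|/k$. By Markov's inequality, at least $n/4$ elements of $A_0$ satisfy \eqref{reg1}. In particular $|C'|\geq k/(48L)\geq3$.

For distinct $c,c'\in C'$ and $a\in A_0$, inequality \eqref{base} gives $d(c,c',a)\leq5\cdot2^j$. For distinct $a,a'\in A_0$, inequalities \eqref{tri} and \eqref{dyadic} give
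$$d(c,c',a)+d(c,c',a')\geq d(c,a,a')\geq2^{j-1}.$$
Hence all but at most one $a\in A_0$ have $\bar d(a)\geq2^{j-2}$, and these satisfy \eqref{reg2}. This finishes Case 2.

In either case, let $\bar h(a)$ be the mean of $h((c'-a)/(c-a))$ over distinct $c,c'\in C'$. Averaging Lemma \ref{lem:twopins} over triples in $C'$ gives $\bar h(a)+\bar h(a')\gg1$ for all distinct $a,a'\in A$. So $\bar h(a)\gg1$ with at most one exception. At least $n/4-2\geq n/8$ of our chosen elements remain, and by \eqref{reg2} and \eqref{dh} they satisfy
$$H(C'-a)\leq1+65(\bar h(a)+2)\ll\bar h(a).$$
At least two thirds of the pairs in $C'\times C'$ are distinct, so $C'-a$ is $\epsilon$-regular for an absolute $\epsilon>0$. Let $A'$ consist of these elements, discarding some if there are more than $|C'|$.
\end{proof}

We can now carry out the descent. For real $x>0$, let $\kappa(x)$ be the least number $\kappa\geq1$ with the following property: whenever $A,C\subset K$ are disjoint and $1\leq|A|=|C|\leq x$, some $a\in A$ has $\gamma(C-a)\geq|C|/\kappa$. Clearly $\kappa(x)\leq\max\{1,x\}$.

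\begin{lemma}\label{lem:descent}
For $x\geq2$ we have $\kappa(x)\leq\exp(O(\sqrt{\log x\log\log M}))$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a sufficiently large absolute constant times $L^5$. We claim that
\begin{equation}\label{rec}
\kappa(x)\leq\Lambda\max\{q,\kappa(x/q)\}\qquad(x>0,\ q\geq2).
\end{equation}
Take disjoint $A,C$ with $1\leq|A|=|C|\leq x$, and define $k$ by $\max_{a\in A}\gamma(C-a)=|C|/k$. We must bound $k$ by the right side of \eqref{rec}, so we may assume that $k>\Lambda q$. Take $A',C'$ from Lemma \ref{lem:reg}, and put $n=|C'|$ and $k'=k/(48L)$. Lemma \ref{lem:second} applies to $A',C',k'$, and we adopt its notation $H,\alpha,\beta$.

Let $Q$ be a disc with $\alpha\geq1$ and $1\leq\beta\leq n/q$. Choose $C''\subset C'\cap Q$ of size $s=\min\{\lceil\alpha/2\rceil,\beta\}\leq x/q$. Any $s$ elements of $A'\cap Q$ include one with $\gamma(C''-a)\geq s/\kappa(x/q)$. So this inequality fails for at most $s-1<\alpha/2$ of them, and
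$$\sum_{a\in A'\cap Q}\gamma((C'\cap Q)-a)\geq\frac{\alpha\min\{\alpha,\beta\}}{4\kappa(x/q)}.$$
This also holds when $\alpha\beta=0$. Integrate over the discs with $\beta\leq n/q$. Using Lemma \ref{lem:second}, and then Lemma \ref{lem:first} with the translation invariance of $m$, we find that
\begin{align*}
\frac{n^2H}{L^3\kappa(x/q)}&\ll\sum_{a\in A'}\int_{a\in Q,\ \beta\leq n/2}\gamma((C'\cap Q)-a)\,dm\\
&\ll LH\sum_{a\in A'}\gamma(C'-a)\leq\frac{LHn^2}{k'}.
\end{align*}
Thus $k=48Lk'\ll L^5\kappa(x/q)$, which proves \eqref{rec}.

By induction, $\kappa(q^j)\leq\Lambda^jq$ for all integers $j\geq0$. Given $x\geq2$, take $q=\exp\sqrt{\ln x\ln\Lambda}\geq2$. If $x\leq\Lambda$, then $\kappa(x)\leq x\leq q$. Otherwise $\Lambda\leq q$, and with $j=\lceil\ln x/\ln q\rceil$ we get
$$\kappa(x)\leq\Lambda^jq\leq\Lambda q^2\leq q^3.$$
Since $\ln\Lambda\ll\log\log M$, the lemma follows.
\end{proof}

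\begin{proof}[Proof of Theorem \ref{thm:general}]
Choose disjoint sets $A'\subset-A$ and $C'\subset C$, each of size $\lfloor n/2\rfloor$. For each $a\in A'$, choose $B_a$ to minimise $|B(C'-a)|/|B|$ among the sets $B\subset\mathbb C\setminus\{0\}$ with $1\leq|B|\leq M$. Let $X$ be the union of $\{0\}$, $A'$, $C'$ and all the sets $B_a$.

Consider the $\mathbb Q$-algebra generated by $X$ and the inverses of the non-zero elements of $X-X$. It is finitely generated, so by the Nullstellensatz its quotient by a maximal ideal is a number field $K$. The quotient map $\pi$ sends units to non-zero elements, and hence is injective on $X$. In particular $\pi(A')$ and $\pi(C')$ are disjoint, and $0\notin\pi(B_a)$. By the definition of $\kappa$, some $a\in A'$ satisfies
$$\frac{|B_a(C'-a)|}{|B_a|}\geq\frac{|\pi(B_a)(\pi(C')-\pi(a))|}{|\pi(B_a)|}\geq\frac{\lfloor n/2\rfloor}{\kappa(n)}.$$
The bound in Lemma \ref{lem:descent} does not depend on $K$. By the choice of $B_a$, the element $-a\in A$ therefore has the required property.
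\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:general} with $C=A$, $B=A\setminus\{0\}$ and $M=|A|$, taking as the set of shifts an arbitrary subset of $A$ of size $\lceil|A|/\log|A|\rceil$. Since $\log|A|\leq\Theta(|A|)^{O(1)}$, every such subset contains an element $a$ with $|A(A+a)|\geq|A|^2/\Theta(|A|)^{O(1)}$. So at most $|A|/\log|A|$ elements fail this bound.
\end{proof}

\section{Further expanders}\label{sec:cors}

\begin{proof}[Proof of Corollary \ref{cor:three}]
Use Theorem \ref{thm:general} with the set of shifts $\pm A$, and with $C=A$, $B=A\setminus\{0\}$ and $M=|A|$. For $a\in A$ we have $A(A\pm a)\subset A(A\pm A)\subset AA\pm AA$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iter}]
We may assume that $|C|=n$. Take $a$ from Theorem \ref{thm:general} with $M=n^s$. For $1\leq j<s$, the set $B=(C+a)^{(j)}\setminus\{0\}$ has at most $M$ elements and contains at least half of $(C+a)^{(j)}$. Hence
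$$|(C+a)^{(j+1)}|\geq\frac n{\Theta(n)^{O_s(1)}}|(C+a)^{(j)}|,$$
and the result follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ratio}]
Let $n=|A|$. Apply Theorem \ref{thm:general} with $B=C=A$ and $M=n$ to every set of $\lceil n/2\rceil$ shifts from $\pm A$. Its conclusion then holds for at least half of all the shifts, so
$$\sum_{a\in A}|A(A\pm a)|\geq2\theta n^3$$
for some $\theta\geq\Theta(n)^{-O(1)}$. Call $(a,c)\in A\times A$ \textit{popular} if $c/a=c'/a'$ for at least $\theta n^2/|A/A|$ pairs $(a',c')\in A\times A$. At most $\theta n^2$ pairs are not popular, and their products $b(c\pm a)$ contribute at most $\theta n^3$ to the sum. So for some $a\in A$ the set
$$T=\{b(c/a\pm1):b,c\in A,\ (a,c)\text{ popular}\}$$
has at least $\theta n^2$ elements. The identity $b(c/a\pm1)=(b/a')(c'\pm a')$ writes each element of $T$ as a product from $(A/A)\times(A\pm A)$ in at least $\theta n^2/|A/A|$ different ways. Therefore
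$$|A/A||A\pm A|\geq\frac{\theta^2n^4}{|A/A|}.$$
\end{proof}

\section*{Appendix}

Lemma \ref{lem:twopins} is in the spirit of the lower bound of Zhang and Zagier for $h(x)+h(1-x)$; see \cite{Za}. In our situation a compactness argument is enough.

\begin{proof}[Proof of Lemma \ref{lem:twopins}]
Let $\eta$ be the sum in question. We may assume that $\eta\leq1$ and, after an affine change of variable, that $c_1=0$ and $c_2=1$. Three of the four ratios are then $1-1/a$, $1-1/a'$ and $1-c_3/a$. Hence $a$, $a'$ and $c_3$ have height $O(1)$, and so do the ten differences $\delta$ between the five points. For archimedean $v$ put
$$X_v=\sum_\delta\big|\ln|\delta|_v\big|,\qquad Y_v=\sum_{p\in\{a,a'\}}\sum_{i=2}^3\left|\ln\frac{|c_i-p|_v}{|c_1-p|_v}\right|.$$
Summing over the archimedean places, we have $\sum w_vY_v\leq2\eta$ and $\sum w_vX_v\leq R$ for an absolute constant $R$. The places with $X_v\leq2R$ therefore have total weight at least $1/2$.

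At such a place, $(\sigma_v(a),\sigma_v(a'),\sigma_v(c_3))$ lies in the fixed compact subset of $\mathbb C^3$ on which all ten differences have modulus in $[e^{-2R},e^{2R}]$. The expression defining $Y_v$ is continuous on this set. It has no zero there, because two circles with different centres cannot share three points. Thus $Y_v\gg1$ at all these places, and so $\eta\gg1$.
\end{proof}

\end{document}
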